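\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{remark*}{Remark}
\newtheorem*{claim*}{Claim}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introconjecture}[introtheorem]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\bX}{\mathbf X}
\newcommand{\Gad}{\mathbf G_{\mathrm{ad}}}
\newcommand{\oG}{\overline G}
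\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\rH}{\mathrm H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\EP}{EP}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Bounds on multiplicities of spherical spaces over $p$-adic fields}
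\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a finite extension of $\Q_p$, and let $\bX$ be a spherical variety of a connected reductive $F$-group $\bG$. We show that the multiplicity $\dim\Hom(\pi,C^\infty(\bX(F)))$ of an irreducible smooth representation $\pi$ of $\bG(F)$ is finite and is bounded independently of $\pi$. Nothing further is assumed about $p$, $\bG$ or $\bX$. For homogeneous spaces we also bound the homological multiplicities. Together with the Archimedean theorem of Kobayashi and Oshima, this proves the bounded multiplicity conjecture stated by Aizenbud and Avni over each local field of characteristic $0$. The bound cannot be chosen independently of $F$.
\end{abstract}

\tableofcontents

\section{Introduction}

A normal variety $\bX$ with an action of a connected reductive group $\bG$ is spherical if, over the algebraic closure, a Borel subgroup has an open orbit on it. Aizenbud and Avni \cite{AA19} showed that spherical spaces over finite fields have uniformly bounded multiplicities when $\bG$ is of type $A$. Shechter \cite{Sh} removed the restriction on the type. These theorems are finite analogs of the following statement.

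\begin{introconjecture}[{\cite[\S1]{AA19}}]\label{conj}
Let $F$ be a local field of characteristic $0$, let $\bG$ be a connected reductive group over $F$, and let $\bX$ be a spherical $\bG$-variety. Then there is a number $C=C(F,\bG,\bX)$ such that
\[
\dim\Hom_{\bG(F)}\big(\pi,C^\infty(\bX(F))\big)\le C
\]
for all irreducible smooth admissible representations $\pi$ of $\bG(F)$.
\end{introconjecture}

For Archimedean $F$ this follows from the work of Kobayashi and Oshima \cite{KO}. We settle the remaining case.

\begin{introtheorem}\label{thm:intro}
Conjecture \ref{conj} holds for every finite extension $F$ of $\Q_p$ and every prime $p$.
\end{introtheorem}

Theorem \ref{thm:main} is a stronger version, which allows unramified twists and bounds all the $\Ext$ groups.

\begin{remark*}
\upshape
The abstract of \cite{AA19} asks, in addition, for one constant that serves all local fields of characteristic $0$. A classical computation shows that this is impossible. Let $\bX$ be the quotient of $\SL_2$ by its diagonal torus. Take a unitary character $\eta$ of $F^\times$ with $\eta^4\ne1$. The principal series $\eta\times\eta^{-1}$ of $\GL_2(F)$ is irreducible under $\SL_2(F)$. For each character $\omega$ with $\omega^2=1$, the integral $\int W(\diag(a,1))\omega(a)d^\times a$ converges on its Whittaker model and is invariant under all $\diag(t,t^{-1})$. These functionals are linearly independent, because the Kirillov model contains $C_c^\infty(F^\times)$. So the multiplicity is at least $|F^\times/F^{\times2}|$, which is $2^{[F:\Q_2]+2}$ for $F\supset\Q_2$.

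We do not know whether one constant serves all fields of large residue characteristic. Our proof does not give this.
\end{remark*}

\subsection{Related results}

Over $p$-adic fields, finiteness of each individual multiplicity was proved by Delorme \cite{De} for symmetric spaces, and by Sakellaridis and Venkatesh \cite[\S5.1]{SV} for wavefront varieties of split groups. To our knowledge, even finiteness was open for general spherical varieties. The finiteness of homological multiplicities is deduced from that of the usual ones by Aizenbud and Sayag \cite{AS}.

The closest earlier result is due to Dagan \cite{Da}. He proves Conjecture \ref{conj} for symmetric spaces of tamely ramified groups when $p$ is odd and exceeds $\operatorname{rank}\bG+1$. In that setting his constant depends only on the rank and on the residue degree of $F$, a uniformity that we do not recover. His proof relies on Yu's construction of supercuspidal representations. Ours uses no construction or classification of them.

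\subsection{Idea of the proof}

We use induction on the semisimple rank. The geometric lemma bounds the multiplicities of all representations that are not supercuspidal. We then bound the supercuspidal ones by computing an average.

We cut the Lie algebra into invariant sets $w$, called windows, by prescribing the eigenvalues up to a bounded error. By the orbit method, a window determines a set $\Irr_w$ of representations, and these sets cover the unitary dual. The Plancherel measure of $\Irr_w$ is $O(D_w)$ for an explicit number $D_w$. A divisibility argument shows that each supercuspidal member of $\Irr_w$ has measure at least a constant times $D_w$. Thus it suffices to bound the Plancherel average of the multiplicity over $\Irr_w$.

In place of the multiplicity, we average the Euler characteristic of a finite complex, obtained by restricting a resolution to convex subsets of a building. The average equals an integral over $T^*\bX$. By convexity, the integral over a single orbit is computed by the homology of contractible sets. By sphericity, the space of orbits above $w$ has volume $O(D_w)$.

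Several of the tools have earlier sources. Resolutions on the building, and the resulting formula for the formal degree, are due to Schneider and Stuhler \cite{SS}. Meyer and Solleveld \cite{MS} extended the resolutions to systems of idempotents and to combinatorially convex subcomplexes; see also \cite{BeS}. Our subcomplexes are only geodesically convex, so we prove the version that we need. Euler--Poincar\'e sums of idempotents are related to invariant subsets of the Lie algebra in \cite{BKV}. The use of Euler characteristics in multiplicity problems follows Prasad \cite{Pr}. The homological use of the geometric lemma is as in \cite{AAG}.

\subsection{Structure of the paper}

In \S\ref{sec:sc} we treat supercuspidal representations. We state the result in \S\S\ref{ss:form}. We construct the convex sets in \S\S\ref{ss:norms}, recall the orbit method in \S\S\ref{ss:orbit}, and define windows in \S\S\ref{ss:win}. The resolutions are built in \S\S\ref{ss:res}. In \S\S\ref{ss:bounds} we estimate their Euler characteristics, and in \S\S\ref{ss:pf} we conclude. In \S\ref{sec:red} we carry out the induction. Appendices \ref{app:size} and \ref{app:int} prove two volume estimates used in \S\ref{sec:sc}.

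\subsection{Conventions}

From now on $F$ is a fixed finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field of size $q$. The absolute value with $|\varpi|=q^{-1}$ is extended to $\overline F$. Algebraic groups over $F$ are denoted by $\bG,\bH,\dots$, their groups of points by $G,H,\dots$, and their Lie algebras by $\fg,\fh,\dots$. The group $\bG$ is connected reductive. A character of $H$ is \emph{unramified} if it is trivial on all compact subgroups. We write $\rH_i(H,-)$ for the derived functors of coinvariants on smooth representations. Thus $\rH_i(H,\pi\otimes\chi)^*=\Ext^i_H(\pi,\chi^{-1})$.

We use two finiteness theorems without further comment. A spherical variety has finitely many Borel orbits over $\overline F$ \cite{Br,Vi}. The first Galois cohomology set of a linear algebraic group over $F$ is finite \cite[III.4]{Se2}; hence the $F$-points of a homogeneous variety form finitely many orbits, each of them open and closed.

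\section{The supercuspidal case}\label{sec:sc}

\subsection{Formulation of the result for the supercuspidal case}\label{ss:form}

\begin{notation}
For a closed subgroup $\bH\subset\bG$, let $m_{\rm sc}(\bG,\bH)$ be the supremum of
\[
\sum_i\dim\rH_i(H,\pi\otimes\chi)
\]
over irreducible supercuspidal representations $\pi$ of $G$ and unramified characters $\chi$ of $H$. Let $m_{\rm ns}(\bG,\bH)$ be the same supremum over the other irreducible smooth $\pi$. An empty supremum is $0$.
\end{notation}

\begin{theorem}\label{thm:sc}
Assume that $\bG/\bH$ is spherical and quasi-affine, that $\bH\cap Z(\bG)$ is finite, and that $m_{\rm ns}(\bG,\bH)<\infty$. Then $m_{\rm sc}(\bG,\bH)<\infty$. Moreover, $\rH_i(H,\pi\otimes\chi)=0$ for $\pi$ supercuspidal, $\chi$ unramified and $i>0$.
\end{theorem}

We keep these assumptions throughout \S\ref{sec:sc} and the appendices. We exclude the trivial case in which $\bG$ is a torus. The constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $F,\bG,\bH$ and on choices that are made once. They never depend on a representation, a character, or the parameters $w$ and $T$ introduced below.

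Let $\Lambda\subset G$ consist of the values at $\varpi$ of the cocharacters of the maximal split central torus, and put $\oG=G/\Lambda$. The map $\oG\to\Gad(F)$ has compact kernel and open image of finite index. Since $\bH\to\Gad$ is finite and $\Lambda$ is torsion free, $H$ embeds in $\oG$ as a closed subgroup. Every irreducible representation of $G$ has an unramified twist that is trivial on $\Lambda$, and the twist can be absorbed in $\chi$. So we only consider representations of $\oG$.

The center of $\oG$ is compact. Therefore an irreducible supercuspidal $\pi$ is unitary, has compactly supported matrix coefficients, and is a direct summand of $\C[\oG/U]$ for a compact open subgroup $U$. It follows that, for $\chi$ unramified,
\begin{equation}\label{eq:proj}
\pi\otimes\chi\ \text{ is a direct summand of }\ \bigoplus_j\C[H/U_j],\qquad U_j\subset H\text{ compact open}.
\end{equation}
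In particular, $\pi\otimes\chi$ is projective over $H$ and over its open subgroups. This proves the last assertion of the theorem.

We identify an irreducible unitary representation with its space of smooth vectors. Let $\mu$ be the Plancherel measure of $\oG$, so that $f(1)=\int\tr\pi(f)\,d\mu(\pi)$ for $f\in C_c^\infty(\oG)$. For a finitely generated projective smooth module $P$, put
\[
\rk P=\int\dim\Hom(P,\pi)\,d\mu(\pi).
\]
This is additive in direct sums. If $\rho$ is a finite dimensional smooth representation of a compact open subgroup $U$, then $\rk(\ind_U^{\oG}\rho)=\dim\rho/\vol U$. If $\pi$ is irreducible supercuspidal, then $\rk\pi=\mu(\{\pi\})>0$. The rank of a bounded complex of such modules is the alternating sum of the ranks of its terms. It is invariant under quasi-isomorphisms, since a bounded acyclic complex of projective modules splits. We use the same notion of rank for any connected reductive $p$-adic group.

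\subsection{Convex sets of norms}\label{ss:norms}

By Chevalley's theorem, the image of $\bH$ in $\Gad$ is the stabilizer of a point $[v]\in\mathbb P(V)$, for some representation $V$ of $\Gad$. Let $\mathbf O$ be the orbit of $[v]$. Choose $d\ge1$ such that the space $I$ of forms of degree $d$ vanishing on $\overline{\mathbf O}\smallsetminus\mathbf O$ has no other common zeros. Put
\[
V_0=[\fg,\fg],\qquad V_1=\operatorname{Sym}^dV,\qquad V_2=I^*.
\]
Let $v_1=v^d$, and let $v_2\ne0$ be its image under the natural map $V_1\to V_2$. The group $H$ acts on $v_1$ and $v_2$ by the same character $\nu:H\to F^\times$.

The field $F$ has finitely many extensions of each degree. Hence there is a finite extension $E_0$ containing the eigenvalues of $\ad\xi$ for all $\xi\in\fg$. Fix a totally ramified cubic extension $E/E_0$.

Let $\mathcal N$ be the space of triples of ultrametric norms on $V_0,V_1,V_2$ \cite{GI}. It is the extended building of $\bG^\sharp=\prod\GL(V_i)\supset\Gad$. Thus it is a proper CAT(0) space on which $G^\sharp$ acts properly and cocompactly. Call a finite direct sum of tensor products of the $V_i$ and their duals a tensor space. A point $x\in\mathcal N$ gives a norm $\|\cdot\|_x$ on every tensor space and on its extension of scalars to $E$, and $\|gu\|_{gx}=\|u\|_x$. On $\End(V_0)\otimes E$ this is an operator norm. Since $\bG^\sharp/\Gad$ is affine, some tensor space $W$ contains a vector $\theta$ with closed orbit and with stabilizer $\Gad$.

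On an apartment, $\log_q\|u\|_x$ is a maximum of functions $\alpha(x)+b$, where $\alpha$ is a weight of the tensor space containing $u$ and $b\in\log_q|E^\times|$. Cut each apartment along the hyperplanes $\alpha(x)\in\log_q|E^\times|$, for all nonzero weights $\alpha$ of the spaces $V_i$, $\End(V_i)$ and $W$. Then subdivide barycentrically. We get a locally finite invariant triangulation of $\mathcal N$ by convex simplices. For $u$ in any of these spaces tensored with $E$, and for $s\in|E^\times|$, the set $\{x:\|u\|_x\le s\}$ is a convex subcomplex. Here and below, simplices are closed and ``convex'' means geodesically convex.

Fix $s\in|F^\times|$ for which
\[
\cB=\{x\in\mathcal N:\|\theta\|_x\le s\}
\]
is nonempty. The group $\oG$ acts properly on $\cB$. The action is also cocompact. Indeed, write $x\in\cB$ as $gx'$ with $g\in G^\sharp$ and $x'$ in a fixed compact set. Then $g^{-1}\theta$ is bounded. As the orbit of $\theta$ is closed, $g$ lies in the product of $\Gad(F)$ and a fixed compact set.

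For $i=1,2$ put $f_i(x)=\log_q\|v_i\|_x$. Then $f_i(hx)=f_i(x)-\log_q|\nu(h)|$ for $h\in H$. By cocompactness, the norm of the equivariant map $V_1\to V_2$ is bounded on $\cB$. After rescaling $v_2$ we may therefore assume that $f_2\le f_1$ on $\cB$.

\begin{notation}
Let $J=\ker|\nu|\subset H$. For a positive integer $T$, put
\[
Y_T^+=\{x\in\cB:f_1(x)\le T\},\qquad Y_T^-=\{x\in Y_T^+:f_2(x)\le-T\}.
\]
If $J=H$, put $N_T=1$. Otherwise, choose $h_0\in H$ that generates $H/J\cong\Z$ and satisfies $|\nu(h_0)|=q^a$ with $a>0$. In this case we take $T$ divisible by $a$, and put $N_T=2T/a$.
\end{notation}

The sets $Y_T^\pm$ are $J$-invariant convex subcomplexes. If $J\ne H$, then $f_2\le f_1$ gives
\begin{equation}\label{eq:shift}
h_0^nY_T^+\subset Y_T^-\qquad\text{for }n\ge N_T.
\end{equation}

\begin{lemma}\label{lem:cocpt}
The simplices of $Y_T^+$ that are not contained in $Y_T^-$ form finitely many $J$-orbits.
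\end{lemma}

\begin{proof}
In this proof, compact sets may depend on $T$ but not on $x$. Let $x\in Y_T^+\smallsetminus Y_T^-$, so that $-T<f_2(x)\le f_1(x)\le T$. Write $x=gx'$ with $g\in\oG$ and $x'$ in a compact set. Then $g^{-1}v_1$ is bounded and $g^{-1}v_2$ is bounded away from $0$. Hence $g^{-1}[v]$ lies in a compact subset of $\mathbf O(F)$. The image of $H$ has finite index in the stabilizer of $[v]$ in $\Gad(F)$, so $\oG/H\to\mathbf O(F)$ is proper. Thus $x=hx''$ with $h\in H$ and $x''$ in a compact set. Since $|f_1(x)|\le T$, there are finitely many possibilities for the coset $Jh$.
\end{proof}

Fix a finite set $\Sigma$ of simplices of $\cB$ with the following property: for every simplex $\tau$ of $\cB$ there is $g\in\oG$ such that all simplices of $\cB$ containing $\tau$ belong to $g\Sigma$.

\subsection{The orbit method}\label{ss:orbit}

Fix a nondegenerate invariant symmetric form $\langle\,,\rangle$ on $\fg$ and a nontrivial additive character $\psi$ of $F$. Give $\fg$ the self-dual measure. Choose a lattice $\fk\subset\fg$ with $[\fk,\fk]\subset p^2\fk$. We take it so small that it lies in $p^2M_n(O_F)$ in a faithful representation of $\bG$, and that the group $K=\exp\fk$ fixes all simplices of $\Sigma$ pointwise. Put $K'=\exp(2\fk)$, and let $\fk^\vee$ be the annihilator of $2\fk$ under $\psi\langle\,,\rangle$. The map $\exp:\Ad(G)\fk\to\oG$ is injective. We normalize the Haar measure of $\oG$ so that this map preserves measures.

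We need the following form of Howe's orbit method \cite{Ho}. It holds for all $p$, including $p=2$.

\begin{theorem}[{\cite[\S2]{BoS}}]\label{thm:orbit}
Pullback by $\exp$ is an isomorphism from the convolution algebra of $K$-conjugation invariant locally constant functions on $K'$ to the convolution algebra of $\Ad(K)$-invariant locally constant functions on the additive group $2\fk$.
\end{theorem}

\begin{definition}
For $g\in\oG$, a \emph{$g$-atom} is a set $\Ad(g)(\Ad(K)\xi+\fk^\vee)$ with $\xi\in\fg$. A set $A\subset\fg$ is \emph{$g$-admissible} if it is a finite union of $g$-atoms, and \emph{admissible} if this holds for some $g$. For such $A$, define $e_A\in C_c^\infty(\oG)$ by
\[
e_A(\exp u)=\int_A\psi\langle\xi,u\rangle\,d\xi\qquad(u\in\Ad(G)\fk),
\]
and by $e_A=0$ outside $\exp(\Ad(G)\fk)$.
\end{definition}

If $A$ is $g$-admissible, then $e_A$ is supported in $gK'g^{-1}$. By Theorem \ref{thm:orbit} it is a self-adjoint idempotent. The assignment $A\mapsto e_A$ is equivariant, and additive on disjoint unions.

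Fix a Haar measure on $\fh$. It determines a left Haar measure on $H$ and a measure on $\fg/\fh$. Give $\fh^\perp$ the measure dual to the latter.

\begin{lemma}\label{lem:idem}
Let $A,A',A_1,\dots,A_n$ be admissible, possibly for different elements $g$.
\begin{enumerate}
\item If $A\cap A'=\emptyset$, then $e_Ae_{A'}=0$. If the $A_i$ are disjoint and cover $A$, then $e_A=\sum e_{A_i}e_A$.
\item Every vector of a smooth representation is fixed by $e_A$ for some $A$.
\item For each atom $\Omega$ there is a power $d_\Omega$ of $p$, with $d_\Omega^2\asymp\vol\Omega$, that divides $\dim e_\Omega\pi$ for every admissible representation $\pi$.
\item $\int_He_A(h)\,dh=\vol(A\cap\fh^\perp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Plancherel formula on $\fg$ gives $(e_Ae_{A'})(1)=\vol(A\cap A')$. Evaluation at $1$ is a trace, so $\|e_Ae_{A'}\|_{L^2}^2=(e_Ae_{A'})(1)$. This proves the first claim. For the second, $e=\sum e_{A_i}$ is now known to be a self-adjoint idempotent, and $\|e_A-ee_A\|^2_{L^2}=\vol A-\sum\vol(A\cap A_i)=0$.

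(2) For $A=p^{-n}\fk^\vee$, the function $e_A$ is the normalized characteristic function of $\exp(2p^n\fk)$.

(3) We may take $\Omega$ to be a $1$-atom. Then $e_\Omega$ is a primitive idempotent of the algebra in Theorem \ref{thm:orbit}. So it is the sum of the central idempotents of one $K$-orbit of irreducible representations of the pro-$p$ group $K'$. Let $d_\Omega$ be their common dimension and $n\le[K:K']$ their number. Then $\vol\Omega=e_\Omega(1)=nd_\Omega^2/\vol K'$.

(4) Let $u\in\Ad(G)\fk$, and suppose that $h\in H$ equals $\exp u$ in $\oG$. Then $h$ lies in a compact subgroup of $H$. Since $\Lambda$ is central, discrete and torsion free, $h=\exp u$ already in $G$. As $\bH$ is algebraic, $\exp u\in H$ if and only if $u\in\fh$. The Jacobian of $\exp$ on $\fh\cap\Ad(G)\fk$ has absolute value $1$. So the left side is the integral over $\fh$ of the Fourier transform of $1_A$, and Fourier inversion applies.
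\end{proof}

\subsection{Windows}\label{ss:win}

For $\xi\in\fg$ we regard $\ad\xi$ as an operator on $V_0\otimes E$. For $t\in E$, let $\delta_\xi(t)$ be the distance from $t$ to its spectrum. Let $\xi_z$ be the component of $\xi$ in the center of $\fg$, on which we fix an ultrametric norm $|\cdot|$.

Choose representatives $\ft_1,\dots,\ft_l$ of the conjugacy classes of Cartan subalgebras, and a point $o\in\cB$. Let $\kappa$ be a power of $q$ that bounds the norms $\|\cdot\|_o$ of the projections of $V_0\otimes E$ to the weight spaces of all the $\ft_i$. Then choose a power $r\ge1$ of $q$ so large that
\begin{equation}\label{eq:small}
\|\ad\eta\|_x\le r/\kappa\quad\text{and}\quad|\eta_z|\le r
\end{equation}
for all $\eta\in\fk^\vee$ and all points $x$ of the simplices in $\Sigma$.

\begin{definition}
Write $\xi\sim\xi'$ if $|\xi_z-\xi_z'|\le r$ and every closed disc of radius $r$ in $E_0$ contains equally many eigenvalues of $\ad\xi$ and of $\ad\xi'$. Eigenvalues are counted with multiplicity. A \emph{window} is an equivalence class $w$ of this relation. We put
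\[
D_w=\prod_\lambda\max(r,|\lambda|)^{1/2},
\]
where $\lambda$ runs over the eigenvalues of $\ad\xi$ for any $\xi\in w$. For $\xi\in\fg$ and a simplex $\sigma\subset\cB$, put
\begin{gather*}
\cB_\xi=\big\{x\in\cB:\ \|(t-\ad\xi)^{-1}\|_x\le\kappa/\delta_\xi(t)\text{ for all $t\in E$ with }\delta_\xi(t)>r\big\},\\
w_\sigma=\{\xi\in w:\sigma\subset\cB_\xi\}.
\end{gather*}
\end{definition}

Windows are $\Ad(G)$-invariant. The set $\cB_\xi$ is a convex subcomplex, and $\cB_{\Ad(g)\xi}=g\cB_\xi$.

\begin{lemma}\label{lem:pert}
If $x\in\cB_\xi$ and $\eta\in\fg$ satisfies \eqref{eq:small} at $x$, then $\xi+\eta\sim\xi$ and $x\in\cB_{\xi+\eta}$. Every $\cB_\xi$ is nonempty, and every window is open and closed.
\end{lemma}

\begin{proof}
If $\delta_\xi(t)>r$, then $t-\ad(\xi+\eta)=(t-\ad\xi)(1-u)$ with $\|u\|_x<1$. So at such $t$ the two resolvents have the same norm, and the two characteristic polynomials have the same absolute value.

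Let $r^+$ be the successor of $r$ in $|E_0^\times|$. Given $b\in E_0$, the choice of $E$ allows us to find $t_1,t_2\in E$ with $r<|t_1-b|<|t_2-b|<r^+$. Both points are at distance more than $r$ from $E_0$. If a polynomial $Q$ splits over $E_0$ and has $n$ roots within distance $r$ of $b$, then
\[
|Q(t_2)/Q(t_1)|=|(t_2-b)/(t_1-b)|^n.
\]
Hence $\xi+\eta\sim\xi$. It follows that $\max(r,\delta_\xi)=\max(r,\delta_{\xi+\eta})$, and so $x\in\cB_{\xi+\eta}$.

By the choice of $\kappa$, we have $o\in\cB_\xi$ for $\xi\in\ft_i$. An arbitrary $\xi$ has conjugates that converge to its semisimple part, and thus also conjugates that converge to an element of some $\ft_i$. By the first assertion, $\cB_\xi\ne\emptyset$. The first assertion now shows that windows are open. They are closed because they partition $\fg$.
\end{proof}

The next lemma is proved in Appendix \ref{app:size}.

\begin{lemma}\label{lem:size}
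For every window $w$ and every $\sigma\in\Sigma$, the set $w_\sigma$ is a union of $O(1)$ many $1$-atoms. Each of these atoms $\Omega$ satisfies $\vol\Omega\asymp D_w^2$, and hence $d_\Omega\asymp D_w$.
\end{lemma}

In particular, for every simplex $\tau$ there is a single $g$ such that all the sets $w_\sigma$ with $\sigma\supset\tau$ are $g$-admissible. The idempotent $e_\sigma:=e_{w_\sigma}$ is supported in the pointwise stabilizer of $\sigma$. If $\tau\subset\sigma$, then $w_\sigma\subset w_\tau$ and $e_\tau e_\sigma=e_\sigma$.

\subsection{Resolutions}\label{ss:res}

A \emph{flag} is a chain $c=(\sigma_0\subsetneq\dots\subsetneq\sigma_k)$ of simplices of $\cB$, that is, a simplex of the barycentric subdivision. We put $|c|=k$, $w_c=w_{\sigma_k}$ and $e_c=e_{\sigma_k}$. The stabilizers of $c$ are denoted by $\oG_c$, $H_c$, and so on.

Fix a window $w$, a convex subcomplex $Y\subset\cB$, and an irreducible unitary representation $\pi$ of $\oG$. Put
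\[
C_k(Y,\pi)=\bigoplus_{c\subset Y,\ |c|=k}e_c\pi,\qquad\pi_Y=\sum_{\sigma\subset Y}e_\sigma\pi.
\]
The spaces $C_k(Y,\pi)$ form a subcomplex of the barycentric chain complex of $Y$ with coefficients in $\pi$. Summation maps $C_0(Y,\pi)$ onto $\pi_Y$.

\begin{proposition}\label{prop:res}
The complex $C_\bullet(Y,\pi)$ is a resolution of $\pi_Y$, and $\pi=\pi_Y\oplus\pi_Y^\perp$.
\end{proposition}

\begin{proof}
We may assume that $Y\neq\emptyset$. For a nonempty closed convex set $Z\subset\cB$, let $\pr(Z)$ be its unique point nearest to $o$. The set $\mathcal P=\{\pr(\sigma):\sigma\subset Y\}$ has finitely many points in each ball. For $y\in\mathcal P$, let $\tau_y$ be the smallest simplex containing $y$, and put
\[
A_y=\{\xi\in w:\ \cB_\xi\cap Y\ne\emptyset,\ \pr(\cB_\xi\cap Y)=y\}.
\]
These sets are disjoint. A local minimum of a convex function is a global one. Hence $A_y$ is obtained from $w_{\tau_y}$ by removing the sets $w_\sigma$ with $\tau_y\subset\sigma\subset Y$ and $\pr(\sigma)\ne y$. So $A_y$ is admissible, and the $e_{A_y}$ are mutually orthogonal idempotents.

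\emph{Step 1: constant coefficients.} Let $Z\subset Y$ be a convex subcomplex. Filter its barycentric chain complex by letting $F_t$ be the span of the flags with $\dist(o,\sigma_0)\le t$. Then $F_t$ is the chain complex of the poset of those simplices of $Z$ that meet the closed ball $B_t$ around $o$. Cover this poset by its subsets $\{\tau:\tau\subset\sigma\}$, where $\sigma$ runs over its elements. Every nonempty intersection of these subsets has a largest element, and so is contractible. The nerve of the cover equals the nerve of the cover of $Z\cap B_t$ by the compact convex sets $\sigma\cap B_t$. Since $Z\cap B_t$ is convex, the nerve theorem shows that $F_t$ either is zero or has the homology of a point.

By uniqueness of nearest points, the graded piece of the filtration at $t$ is a direct sum of complexes $Q_y(Z)$. Here $y\in\mathcal P$ has distance $t$ from $o$, and $Q_y(Z)$ is spanned by the flags with $\pr(\sigma_0)=y$. We conclude that $Q_y(Z)$ is acyclic unless $y=\pr(Z)$. In that case its homology is $\C$ in degree $0$, generated by the flag $(\tau_y)$.

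\emph{Step 2: coefficients in $\pi$.} Filter $C_\bullet(Y,\pi)$ in the same way, and let $Q_y$ be the summands of the graded pieces. All simplices that occur in $Q_y$ contain $\tau_y$, so their sets $w_\sigma$ are $g$-admissible for a common $g$. Choose a point $\xi_\Omega$ in each $g$-atom $\Omega\subset w_{\tau_y}$. Then
\[
Q_y=\bigoplus_\Omega e_\Omega\pi\otimes Q_y(\cB_{\xi_\Omega}\cap Y).
\]
By Step 1, the homology of $Q_y$ is $e_{A_y}\pi$ in degree $0$. Consider the map $\bigoplus_ye_{A_y}\pi\to C_\bullet(Y,\pi)$ that places $e_{A_y}\pi$ at the flag $(\tau_y)$. It is a quasi-isomorphism on graded pieces, and hence a quasi-isomorphism. Its composition with the summation map is injective, by orthogonality. Thus $C_\bullet(Y,\pi)$ resolves $\pi_Y$, and $\pi_Y=\bigoplus_ye_{A_y}\pi$.

\emph{Step 3: the complement.} We claim that $\bigcup_yA_y$ is closed. Let $\xi\in w$ lie outside it, so that $\cB_\xi\cap Y=\emptyset$. By cocompactness, the distances between simplices of $\cB$ take finitely many values in any bounded interval. So the convex function $\dist(\cdot,Y)$ attains a positive minimum on $\cB_\xi$, say at $x$. All the sets $w_\sigma$ are open and closed. Hence, for $\xi'$ near $\xi$, the sets $\cB_{\xi'}$ and $\cB_\xi$ coincide near $x$. Then $x$ also minimizes $\dist(\cdot,Y)$ on $\cB_{\xi'}$, and so $\cB_{\xi'}\cap Y=\emptyset$. As $w$ is closed, this proves the claim.

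It follows that a compact set meets only finitely many of the disjoint open sets $A_y$. By Lemma \ref{lem:idem}(1,2), each $u\in\pi$ is killed by all but finitely many $e_{A_y}$. The vector $u-\sum_ye_{A_y}u$ is orthogonal to $\pi_Y$.
\end{proof}

Let $\Irr_w$ be the set of irreducible unitary $\pi$ for which the subspace $\pi_\cB$ defined by $w$ is nonzero. This subspace is invariant, so it then equals $\pi$.

\begin{corollary}\label{cor:planch}
The sets $\Irr_w$ cover the unitary dual of $\oG$. We have $\mu(\Irr_w)\ll D_w$. If $\pi\in\Irr_w$ is supercuspidal, then $\mu(\{\pi\})\gg D_w$.
\end{corollary}

\begin{proof}
Take $Y=\cB$ and let $w$ vary. By Lemma \ref{lem:pert}, the sets $A_y$ of the preceding proof form an open partition of $\fg$. By Lemma \ref{lem:idem}(1,2), their idempotents do not all kill a given nonzero vector. This proves the first claim.

If $\pi\in\Irr_w$, then $e_\Omega\pi\ne0$ for one of the $O(1)$ atoms of Lemma \ref{lem:size}. For each of them,
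\[
d_\Omega\cdot\mu\{\pi:e_\Omega\pi\ne0\}\le\int\dim e_\Omega\pi\,d\mu=e_\Omega(1)=\vol\Omega.
\]
Since $\vol\Omega/d_\Omega\asymp D_w$, the second claim follows.

For the third, $C_\bullet(\cB,\pi)$ is a projective resolution of the projective module $\pi$. Comparing ranks, we get
\[
0<\mu(\{\pi\})=\sum_{c\bmod\oG}(-1)^{|c|}\frac{\dim e_c\pi}{\vol\oG_c}.
\]
The numbers $\vol\oG_c$ are finitely many fixed rational multiples of $\vol K$. Let $d$ be the smallest of the numbers $d_\Omega$ in Lemma \ref{lem:size}. They are all powers of $p$, so $d$ divides every $\dim e_c\pi$. Thus $\mu(\{\pi\})$ is a positive integer times $d$ times a fixed positive constant. Finally, $d\asymp D_w$.
\end{proof}

\subsection{Bounds on the truncated Euler characteristic}\label{ss:bounds}

Fix a window $w$. Let $\cF_T$ be the set of flags of $Y_T^+$ that are not flags of $Y_T^-$. For an irreducible unitary $\pi$, put
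\[
\pi_T=\pi_{Y_T^+}\cap\pi_{Y_T^-}^\perp,\qquad
\EP_T(\pi)=\sum_{c\in J\backslash\cF_T}(-1)^{|c|}\dim(e_c\pi)^{H_c}.
\]
The sum is finite by Lemma \ref{lem:cocpt}, and it vanishes for $\pi\notin\Irr_w$. The groups $H_c$ are compact, so they lie in $J$.

By Proposition \ref{prop:res}, $\pi_T$ is a $J$-invariant orthogonal direct summand of $\pi$. It is resolved by $C_\bullet(Y_T^+,\pi)/C_\bullet(Y_T^-,\pi)$, which is the sum of the projective modules $\ind_{H_c}^Je_c\pi$ for $c\in J\backslash\cF_T$. An unramified character $\chi$ is trivial on each $H_c$. Therefore, for every such $\chi$,
\begin{equation}\label{eq:EP}
\EP_T(\pi)=\sum_i(-1)^i\dim\rH_i(J,\pi_T\otimes\chi).
\end{equation}

\begin{lemma}\label{lem:lower}
Let $\pi\in\Irr_w$ be supercuspidal. Then $\EP_T(\pi)\ge0$, and for every unramified $\chi$,
\[
\dim(\pi\otimes\chi)_H\le\liminf_{T\to\infty}\frac{\EP_T(\pi)}{N_T}.
\]
\end{lemma}

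\begin{proof}
By \eqref{eq:proj}, $\pi_T\otimes\chi$ is projective over $J$. So $\EP_T(\pi)=\dim(\pi_T\otimes\chi)_J\ge0$.

Let $u_1,\dots,u_n\in\pi$ be linearly independent in $(\pi\otimes\chi)_H$. Since $\pi=\pi_\cB$, they lie in the sum of finitely many spaces $e_\sigma\pi$. Since matrix coefficients have compact support, $e_\sigma u_i=0$ for all but finitely many $\sigma$. Choose $T_0$ such that $|f_1|,|f_2|<T_0$ on both of these finite sets of simplices. Then $hu_i\in\pi_T$ for all $h\in H$ with $\big|\log_q|\nu(h)|\big|\le T-T_0$.

If $J=H$, this gives $\EP_T(\pi)\ge n$ for $T\ge T_0$. Suppose that $J\ne H$. By \eqref{eq:proj}, the $\C[h_0^{\pm1}]$-module $(\pi\otimes\chi)_J$ is torsion free. The images of the $u_i$ in it are independent modulo $h_0-1$, so they are independent over $\C[h_0^{\pm1}]$. Thus the vectors $h_0^ju_i$ with $|j|a\le T-T_0$ are linearly independent in $(\pi_T\otimes\chi)_J$. Their number is asymptotic to $nN_T$.
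\end{proof}

\begin{lemma}\label{lem:upper}
If $\pi$ is not supercuspidal, then $|\EP_T(\pi)|\le N_T\,m_{\rm ns}(\bG,\bH)$.
\end{lemma}

\begin{proof}
If $J=H$, this follows from \eqref{eq:EP}, because $\pi_T$ is a summand of $\pi$.

Suppose that $J\ne H$. Put $R=\C[h_0^{\pm1}]$ and $b_i=\dim\rH_i(J,\pi_T)$. By \eqref{eq:shift}, the $J$-invariant summands $h_0^{jN_T}\pi_T$, $j\in\Z$, are mutually orthogonal. The orthogonal projections onto them show that the direct sum of their homologies embeds in $\rH_i(J,\pi)$. Hence $\rH_i(J,\pi)$ contains a free $\C[h_0^{\pm N_T}]$-module of rank $b_i$. It therefore contains a free $R$-module $P_i$ of rank at least $b_i/N_T$.

The quotient $\rH_i(J,\pi)/P_i$ has countable dimension. So there is $z\in\C^\times$ such that $h_0-z$ is injective on this quotient for all $i$. Let $\chi_z$ be the character of $H/J$ sending $h_0$ to $z^{-1}$. We get embeddings
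\[
P_i/(h_0-z)\hookrightarrow\rH_i(J,\pi)/(h_0-z)\hookrightarrow\rH_i(H,\pi\otimes\chi_z).
\]
The second comes from the Hochschild--Serre sequence for $H/J\cong\Z$. Hence $\sum b_i\le N_T\,m_{\rm ns}(\bG,\bH)$, and we conclude by \eqref{eq:EP}.
\end{proof}

It remains to bound the average of $\EP_T$. Let $M=\oG\times^H\fh^\perp$ be the cotangent bundle of $\oG/H$. It carries the Liouville measure and the moment map $\Phi[g,\xi]=\Ad(g)\xi$. For $m\in M$, let $\bS_m$ be the identity component of the stabilizer in $\bG$ of a lift of $m$ to $T^*(\bG/\bH)$. The next lemma is the only place in this section where we use that $\bG/\bH$ is spherical and quasi-affine. It is proved in Appendix \ref{app:int}.

\begin{lemma}\label{lem:int}
Outside an invariant null set, the groups $\bS_m$ are reductive and form finitely many $G$-conjugacy classes. Choose Haar measures on the groups $S_m$ compatibly with conjugation. Let $\varphi\in C_c^\infty(M)$ be supported in $\Phi^{-1}(w)$. Then $O_m(\varphi)=\int_{\oG/S_m}\varphi(gm)\,dg$ converges absolutely for almost all $m$, and
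\[
\Big|\int_M\varphi\Big|\ll D_w\cdot\esssup_m|O_m(\varphi)|.
\]
The implied constant does not depend on $\varphi$.
\end{lemma}

\begin{proposition}\label{prop:avg}
$\big|\int\EP_T(\pi)\,d\mu(\pi)\big|\ll N_TD_w$.
\end{proposition}

\begin{proof}
The idempotent $e_c$ is supported in $\oG_c$ and commutes with $\oG_c$. By the Plancherel formula and Lemma \ref{lem:idem}(4),
\begin{equation}\label{eq:term}
\int\dim(e_c\pi)^{H_c}d\mu(\pi)=\frac1{\vol H_c}\int_{H_c}e_c
=\frac{\vol(w_c\cap\fh^\perp)}{\vol H_c}
=\frac{\vol\big(\oG_c\times^{H_c}(w_c\cap\fh^\perp)\big)}{\vol\oG_c}.
\end{equation}
Let $n(c)$ be the number of cosets $hJ\in H/J$ with $c\in h\cF_T$. It equals the number of $J$-orbits in $Hc\cap\cF_T$. For $m=[g,\xi]\in M$, put $n_m(c)=n(g^{-1}c)$ if $\Phi(m)\in w_c$, and $n_m(c)=0$ otherwise. Then $n_{gm}(gc)=n_m(c)$. By Lemma \ref{lem:cocpt}, the function $m\mapsto n_m(c)$ belongs to $C_c^\infty(M)$. Define
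\[
\varphi(m)=\sum_{c\bmod\oG}(-1)^{|c|}\frac{n_m(c)}{\vol\oG_c}.
\]
Integrate the term of $c$ by splitting $M$ according to the double cosets $\oG_cgH$, which correspond to the $H$-orbits in $\oG c$. By \eqref{eq:term} we obtain
\[
\int_M\varphi=\int\EP_T\,d\mu.
\]
By Lemma \ref{lem:int}, it suffices to prove that $|O_m(\varphi)|\ll N_T$ on almost every orbit. We may take $m=[1,\xi]$ with $\xi\in w$. Put $S=S_m\subset H$. Splitting $\oG/S$ into $\oG_c$-orbits gives
\begin{equation}\label{eq:orb}
O_m(\varphi)=\sum_{c\subset\cB_\xi,\ c\bmod S}(-1)^{|c|}\frac{n(c)}{\vol S_c}.
\end{equation}
For almost every orbit this sum converges absolutely, by Lemma \ref{lem:int} applied to the functions $m\mapsto n_m(c)$. The compact subgroups of the reductive group $S$ have bounded volume. So the sum has finitely many nonzero terms. It is therefore the rank of the bounded complex of finitely generated projective $S$-modules
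\[
\bigoplus_{h\in H/J}C_\bullet\big(\cB_\xi\cap hY_T^+,\ \cB_\xi\cap hY_T^-;\ \C\big),
\]
whose summands are relative barycentric chain complexes.

Both members of each pair are convex. So the summand of $h$ is acyclic unless the first member is nonempty and the second is empty, in which case its homology is $\C$ in degree $0$. Let $I_\xi\subset H/J$ be the set of these exceptional $h$. We have $|I_\xi|\le N_T$: this is clear if $J=H$, and follows from \eqref{eq:shift} otherwise. The group $S$ preserves the finite set $I_\xi$ and acts by translations on the torsion free group $H/J$. So it acts trivially on $I_\xi$.

Thus our complex resolves the trivial $S$-module $\C^{I_\xi}$. Its rank is $|I_\xi|\,\epsilon(S)$, where $\epsilon(S)$ is the rank of any finite resolution of $\C$ by finitely generated projective modules. Such a resolution is given by the extended building of $S$; the number $\epsilon(S)$ is the density of Serre's Euler--Poincar\'e measure \cite{Se1}. By Lemma \ref{lem:int}, $\epsilon(S_m)$ takes finitely many values.
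\end{proof}

\subsection{Proof of the result for the supercuspidal case (Theorem \ref{thm:sc})}\label{ss:pf}

\begin{proof}
Let $\pi$ be an irreducible supercuspidal representation of $\oG$. By Corollary \ref{cor:planch}, it lies in some $\Irr_w$. The function $\EP_T$ of this window vanishes outside $\Irr_w$, and is nonnegative on supercuspidal representations by Lemma \ref{lem:lower}. By Lemma \ref{lem:upper}, Proposition \ref{prop:avg} and Corollary \ref{cor:planch},
\[
\mu(\{\pi\})\EP_T(\pi)\le\Big|\int\EP_T\,d\mu\Big|+N_T\,m_{\rm ns}(\bG,\bH)\,\mu(\Irr_w)\ll N_TD_w.
\]
Since $\mu(\{\pi\})\gg D_w$, we get $\EP_T(\pi)\ll N_T$. Lemma \ref{lem:lower} now gives $\dim(\pi\otimes\chi)_H\ll1$. The higher homology vanishes by \eqref{eq:proj}.
\end{proof}

\section{Reduction to the supercuspidal case}\label{sec:red}

\subsection{Formulation of the main result}

\begin{theorem}\label{thm:main}
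Let $\bG$ be a connected reductive group over $F$, and let $\bH$ be a closed $F$-subgroup such that $\bG/\bH$ is spherical. Then there is a number $C$ such that
\[
\sum_{i\ge0}\dim\Ext_H^i(\pi,\chi)\le C
\]
for all irreducible smooth representations $\pi$ of $G$ and all unramified characters $\chi$ of $H$. Equivalently, $m_{\rm sc}(\bG,\bH)$ and $m_{\rm ns}(\bG,\bH)$ are finite.
\end{theorem}

This implies Theorem \ref{thm:intro}. Indeed, $\bX(F)$ is a union of finitely many orbits $Gx_j$, and the stabilizers $\bH_j$ of the $x_j$ are spherical. Evaluation at the $x_j$ embeds $\Hom_G(\pi,C^\infty(\bX(F)))$ in $\bigoplus_j\Hom_{H_j}(\pi,\C)$.

\subsection{Proof of the main result (Theorem \ref{thm:main})}

\begin{lemma}\label{lem:ns}
Assume that Theorem \ref{thm:main} holds for all groups of smaller semisimple rank than $\bG$. If $\bG/\bH$ is spherical, then $m_{\rm ns}(\bG,\bH)<\infty$.
\end{lemma}

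\begin{proof}
Fix a proper parabolic $F$-subgroup $\mathbf P$, with unipotent radical $\mathbf U$ and Levi quotient $\bL$. Let $\Pi$ be the parabolic induction of an irreducible supercuspidal representation $\rho$ of $L$. We first bound the homology of $\Pi\otimes\chi$.

The group $H$ has finitely many orbits on $P\backslash G$, and they give a finite filtration of $\Pi\otimes\chi$. Consider one graded piece, and conjugate $\mathbf P$ so that its orbit passes through the base point. Put $Q=H\cap P$. By Shapiro's lemma, the homology of this piece is $\rH_\bullet(Q,\rho\otimes\chi')$. Here $\chi'$ is the product of $\chi$ and powers of modular characters, so it is unramified.

Let $\bH_L$ be the image of $\bH\cap\mathbf P$ in $\bL$. The variety $\mathbf P/(\bH\cap\mathbf P)\subset\bG/\bH$ has finitely many orbits of a Borel subgroup of $\mathbf P$ over $\overline F$. So $\bL/\bH_L$ is spherical. The map $Q\to H_L$ is onto, because $\bH\cap\mathbf U$ is unipotent. Its kernel is an increasing union of compact subgroups and acts trivially on $\rho\otimes\chi'$. Hence
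\[
\rH_\bullet(Q,\rho\otimes\chi')=\rH_\bullet(H_L,\rho\otimes\chi').
\]
An element of $P$ lies in a compact subgroup if its image in $L$ does, so $\chi'$ is also unramified on $H_L$. We can now apply the assumption to $(\bL,\bH_L)$. There are finitely many orbits and finitely many conjugacy classes of $\mathbf P$. We obtain a number $b$, independent of $\mathbf P,\rho,\chi$ and $i$, with $\dim\rH_i(H,\Pi\otimes\chi)\le b$.

Every irreducible $\pi$ that is not supercuspidal is a quotient of such a $\Pi$. Moreover, $\Pi$ has no supercuspidal subquotients, and its length is at most the order $n$ of the Weyl group \cite[\S2]{BZ}. Let $b_i$ be the supremum of $\dim\rH_i(H,\pi\otimes\chi)$ over these $\pi$ and all unramified $\chi$. The long exact sequence gives $b_0\le b$ and $b_i\le b+nb_{i-1}$. So every $b_i$ is finite. Finally, $H$ acts properly on the extended building of $G$, so $b_i=0$ when $i$ exceeds the dimension of that building.
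\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on the semisimple rank. By Lemma \ref{lem:ns}, $m_{\rm ns}$ is finite for all spherical pairs of the given semisimple rank. It remains to bound $m_{\rm sc}(\bG,\bH)$.

By Chevalley's theorem, $\bH$ is the stabilizer of a line $Fu$ in a representation of $\bG$. Let $\mathbb G_m$ act on this representation by scalars. The stabilizer of $u$ in $\bG\times\mathbb G_m$ projects isomorphically onto $\bH$. The orbit of $u$ is quasi-affine. It is also spherical, being a $\mathbb G_m$-torsor over $\bG/\bH$. Replacing $\bG$ by $\bG\times\mathbb G_m$ and $\pi$ by $\pi\boxtimes1$, we may assume that $\bG/\bH$ is quasi-affine.

Put $\mathbf A=(\bH\cap Z(\bG))^\circ$, and choose a central torus $\mathbf A'$ such that $\mathbf A\times\mathbf A'\to Z(\bG)^\circ$ is an isogeny. Let $\bG'=\mathbf A'[\bG,\bG]$ and $\bH'=\bH\cap\bG'$. Then $\bG'/\bH'=\bG/\bH$ is spherical for $\bG'$, and $\bH'\cap Z(\bG')$ is finite. So Theorem \ref{thm:sc} applies to $(\bG',\bH')$.

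Let $\pi$ be an irreducible supercuspidal representation of $G$. Its restriction to $G'$ is a direct sum of at most $[G:G'A]<\infty$ irreducible supercuspidal representations. Therefore $\dim(\pi\otimes\chi)_{H'}$ is bounded, and the higher homology of $H'$ vanishes. By the Hochschild--Serre sequence,
\[
\rH_i(H,\pi\otimes\chi)=\rH_i\big(H/H',(\pi\otimes\chi)_{H'}\big).
\]
The group $H/H'$ is an open subgroup of the group of $F$-points of the torus $\bG/\bG'$. So it is the product of a compact group and $\Z^j$ for some $j$. By the Koszul complex, the total dimension of the homology is at most $2^j\dim(\pi\otimes\chi)_{H'}$.
\end{proof}

\appendix

\section{The size of a window}\label{app:size}

In this appendix we prove Lemma \ref{lem:size}. The main point is that the resolvent condition keeps $\xi$ close to a Cartan subalgebra.

\begin{claim*}
There are compact sets $\mathcal K\subset G$ and $\mathcal L\subset\fg$ with the following property. For every window $w$ and every $\sigma\in\Sigma$, each $\xi\in w_\sigma$ can be written as
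\[
\xi=\Ad(g)(z+\eta),\qquad g\in\mathcal K,\quad z\in\ft_1\cup\dots\cup\ft_l,\quad\eta\in\mathcal L,\quad[z,\eta]=0.
\]
\end{claim*}

\begin{proof}
Call a sequence $\xi_n\in\fg$ \emph{controlled} if there are a number $\kappa'$ and nonempty sets $\Xi_n\subset E$ of bounded cardinality such that the following holds. Whenever $t\in E$ and $\dist(t,\Xi_n)>r$, the operator $t-\ad\xi_n$ is invertible and
\[
\|(t-\ad\xi_n)^{-1}\|_o\le\kappa'/\dist(t,\Xi_n).
\]
A sequence of elements of the sets $w_\sigma$, with $w$ and $\sigma\in\Sigma$ varying, is controlled. So is the conjugate of a controlled sequence by a bounded sequence in $G$.

It suffices to prove the following statement for every connected reductive $\bL\subset\bG$: a controlled sequence in $\fl$ has a subsequence of the form $\Ad(g_n)(z_n+\eta_n)$, where $g_n\in L$ and $\eta_n\in\fl$ are bounded, the $z_n$ lie in one Cartan subalgebra of $\fl$, and $[z_n,\eta_n]=0$. Indeed, counterexamples to the claim for exhausting sequences of compact sets would contradict the case $\bL=\bG$. We use induction on $\dim\bL$.

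Suppose that $\fl$ has a nonzero center, and let $\zeta_n$ be the central component of $\xi_n$. The center decomposes $V_0\otimes E$ into weight spaces, which $\ad\xi_n$ preserves. Hence $\xi_n-\zeta_n$ is controlled, with the sets $\bigcup_\alpha(\Xi_n-\alpha(\zeta_n))$, where $\alpha$ runs over the weights. We apply the induction hypothesis to $[\bL,\bL]$ and add $\zeta_n$ to $z_n$.

Now let $\bL$ be semisimple. If $\xi_n$ has a bounded subsequence, we take $z_n=0$. Otherwise, after passing to a subsequence, there are $a_n\in F$ with $|a_n|\to\infty$ and $\xi_n/a_n\to s\ne0$. We may also assume that the sets $\Xi_n/a_n$ converge, point by point, in $E\cup\{\infty\}$. Let $\Xi$ be the set of finite limits. Passing to the limit, we get
\[
\|(t-\ad s)^{-1}\|_o\le\kappa'/\dist(t,\Xi)\qquad(t\in E\smallsetminus\Xi).
\]
The eigenvalues of $\ad s$ lie in $E$, so its resolvent has only simple poles. Hence $s$ is semisimple. Its centralizer $\fl_s$ is a proper reductive subalgebra of $\fl$ of the same rank, and the action map $L\times\fl_s\to\fl$ is a submersion at $(1,s)$. So, for large $n$, $\xi_n=\Ad(g_n)\xi_n'$ with $g_n\to1$ and $\xi_n'\in\fl_s$. We apply the induction hypothesis to $\xi_n'$.
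\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:size}]
The set $w_\sigma$ is $\Ad(K)$-invariant. By \eqref{eq:small} and Lemma \ref{lem:pert}, it is invariant under translation by $\fk^\vee$. So it is a union of $1$-atoms.

Decompose $\xi\in w_\sigma$ as in the claim, with $z\in\ft_i$. Since $z$ and $\eta$ commute, the eigenvalues of $\ad z$ can be matched with those of $\ad\xi$ up to an error $O(1)$. The central components of $z$ and $\xi$ also differ by $O(1)$. The roots and the central component embed $\ft_i$ linearly. Therefore $z$ lies in one of $O(1)$ translates, determined by $w$, of a fixed bounded subset of $\ft_i$. Covering $\mathcal K$ by finitely many cosets $Kg$, we see that $w_\sigma$ consists of $O(1)$ atoms.

Let $\Omega=\Ad(K)\xi+\fk^\vee$. For $u\in\fk$ we have
\[
\Ad(\exp u)\xi-\xi=\frac{e^{\ad u}-1}{\ad u}[u,\xi],
\]
and the operator on the right is an automorphism of $\fk^\vee$. So $\exp u$ fixes $\xi+\fk^\vee$ if and only if $[u,\xi]\in\fk^\vee$. Since $\exp$ preserves measures,
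\[
\vol\Omega/\vol\fk^\vee=\big[\,[\fk,\xi]+\fk^\vee:\fk^\vee\big].
\]
This index changes by a bounded factor when $\xi$ is conjugated or translated by a bounded element, and when the two lattices are replaced by other fixed lattices. We may therefore replace $\xi$ by $z$, extend scalars to $E_0$, and use lattices adapted to the root decomposition of $\ft_i$. This gives
\[
\vol\Omega\asymp\prod_\alpha\max(1,|\alpha(z)|)\asymp D_w^2.\qedhere
\]
\end{proof}

\section{Integration on the cotangent bundle}\label{app:int}

In this appendix we derive Lemma \ref{lem:int} from two results of Knop; see \cite[Satz 5.4, Satz 7.1]{Kn90}, \cite[\S3]{Kn94}, and the exposition in \cite[\S8]{Ti}. They say that, for $m$ in a dense open subset of $\bM=T^*(\bG/\bH)$:
\begin{enumerate}
\item[(a)] $\Phi(m)$ is semisimple, because $\bG/\bH$ is quasi-affine;
\item[(b)] the orbit of $m$ is coisotropic, that is, $(\fg m)^\perp\subset\fg m$, because $\bG/\bH$ is spherical.
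\end{enumerate}
We also use the general identities $\ker d_m\Phi=(\fg m)^\perp$ and $\operatorname{im}d_m\Phi=\fs_m^\perp$.

\begin{proof}[Proof of Lemma \ref{lem:int}]
The space $M$ is the quotient of an open and closed invariant subset of $\bM(F)$ by a free and proper action of $\Lambda$. We can write $\varphi$ as the sum of the $\Lambda$-translates of a test function supported above $w$. The two functions have the same integral and the same orbital integrals. So we may work with $G$ and $\bM(F)$.

Let $\bM^\circ\subset\bM$ be a dense open invariant $F$-subvariety on which (a) and (b) hold, and on which the stabilizers of $m$ and of $\Phi(m)$ have constant dimension. Its complement has measure zero. For $m\in\bM^\circ(F)$, the centralizer $\bL$ of $\Phi(m)$ is connected reductive. It is determined by a maximal $F$-torus and a set of roots, so there are finitely many such $\bL$ up to $G$-conjugacy. Fix one of them, and put
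\[
\Delta(\lambda)=\det(\ad\lambda|_{\fl^\perp})\quad(\lambda\in\fl),\qquad
\bM_L=\{m\in\bM^\circ:\Phi(m)\in\fl,\ \Delta(\Phi(m))\ne0\}.
\]

This is the usual symplectic cross-section. At its points $\Phi$ is transversal to $\fl$, so it is smooth. The decomposition $T_m\bM=\fl^\perp m\oplus T_m\bM_L$ is orthogonal for the symplectic form, and on the first summand the form is $\pm\langle\Phi(m),[\cdot,\cdot]\rangle$. Hence $G\times^L\bM_L(F)\to\bM(F)$ is a local isomorphism. With respect to the Liouville measures, its Jacobian is a constant times $|\Delta(\Phi(m))|^{1/2}$.

For $m\in\bM_L$, the centralizer of $\Phi(m)$ in $\fg$ is contained in $\fl$ and has the same dimension, so it equals $\fl$. Thus the local isomorphism above has constant degree $[N_G(\bL):L]$ onto its image. As $\bL$ runs over the conjugacy classes, these images partition $\bM^\circ(F)$.

It also follows that $\Phi(\bM_L)$ lies in the center of $\fl$. From $\operatorname{im}d_m\Phi=\fs_m^\perp$ we get $[\bL,\bL]\subset\bS_m\subset\bL$. So $\bS_m$ is reductive, and $\bL$ acts on $\bM_L$ through a torus. A torus acting on a variety has only finitely many different stabilizers. Here they all have the same dimension, so $\bS_m$ is constant on each connected component of $\bM_L$. This proves the first assertion of the lemma. The Haar measures can be chosen compatibly, because algebraic automorphisms of a reductive group preserve Haar measure.

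Fix a connected component $\bM'$ of the $F$-variety $\bM_L$ that has an $F$-point. Let $\bS$ be its common group $\bS_m$, and put $\fa=\fl\cap\fs^\perp$. This is a subspace of the center of $\fl$, dual to $\fl/\fs$. On a cotangent bundle $\Phi(m)$ is orthogonal to $\fs_m$. So $\Phi$ maps $\bM'$ to $\fa$, and this map is smooth. By (b), its tangent kernel at $m$ is $\fl m$. Hence the geometric components of its fibers are $\bL$-orbits, and their number is bounded. Only finitely many stabilizers occur, and each has finite Galois cohomology. So the $F$-points of the fiber over $\lambda\in\fa$ form $O(1)$ orbits of $L$. Let $\mathcal R(\lambda)$ be a set of representatives.

The subspace $\fl m\cong\fl/\fs$ is Lagrangian in $T_m\bM'$, with quotient $\fa$. The symplectic form induces the natural pairing between the two. So the Liouville measure of $\bM'(F)$ is a constant times the product of a Haar measure $d\lambda$ on $\fa$ and the Haar measure of $L/S$ along the fibers. Consequently, the contribution of $\bM'$ to $\int\varphi$ is a fixed constant times
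\[
\int_{\fa\cap w}|\Delta(\lambda)|^{1/2}\sum_{m\in\mathcal R(\lambda)}\frac{O_m(\varphi)}{[L_m:S]}\,d\lambda.
\]
Applied to $|\varphi|$, this formula gives absolute convergence almost everywhere. On $\fa\cap w$ we have $|\Delta|^{1/2}\le D_w$. The window prescribes the central component of $\lambda$ and, up to a permutation, the values of the roots at $\lambda$, with error at most $r$. So $\fa\cap w$ lies in $O(1)$ translates of a fixed bounded set, and $\vol(\fa\cap w)\ll1$. Summing over the finitely many pairs $(\bL,\bM')$ gives the estimate.
\end{proof}

\end{document}
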